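# Power laws without logarithms in the Baxter–Wu model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Baxter–Wu model is the Ising model on the triangular lattice with a three-spin interaction on each face. It has been predicted to have the critical exponents of the four-state Potts model, but none of its logarithmic corrections.

We prove this prediction for the two-point function, which we determine up to constants at and above the critical temperature. In particular, $\eta=1/4$, $\nu=2/3$ and $\gamma=7/6$. The starting point is that the model is coupled to the positively associated spin representation of the loop $O(2)$ model introduced by Duminil-Copin, Glazman, Peled and Spinka, with the temperature acting as the external field. Positive association allows us to continue low-temperature formulas up to the critical point, and to compare critical and off-critical measures. The correlation length is bounded by a strengthened data-processing inequality for corner transfer matrices.

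## 1 Introduction

### 1.1 Historical background

Let $\mathbb T$ be the triangular lattice with edges of unit length, and let $\mathbb T_1,\mathbb T_2,\mathbb T_3$ be its three sublattices. Given a finite $V\subset\mathbb T$ and $K>0$, the *Baxter–Wu model* gives to each $\sigma\in\{\pm1\}^{\mathbb T}$ equal to $+1$ outside $V$ a probability proportional to
$$\exp\Big(K\sum_{\text{faces }abc}\sigma_a\sigma_b\sigma_c\Big),$$
where the sum is over faces meeting $V$. By Griffiths' inequalities, these measures converge as $V\nearrow\mathbb T$ to a state $\langle\cdot\rangle_K$ invariant under all automorphisms of $\mathbb T$. Write $M(K)=\langle\sigma_0\rangle_K$, and let $f(K)$ be the limit of the logarithm of the partition function per site.

The model is self-dual [WG72, MG72], with self-dual point
$$K_c=\tfrac12\log(1+\sqrt2).$$
Baxter and Wu [BW73, Bax74] solved it by the Bethe ansatz and found $\alpha=\nu=2/3$. Baxter, Sykes and Watts [BSW75] conjectured a product formula for $M$, which gives $\beta=1/12$. Scaling then suggests $\eta=1/4$ and $\gamma=7/6$. These are the exponents of the four-state Potts model. In that model the power laws should be multiplied by logarithms [CNS80], while in the Baxter–Wu model they should not; see [DG+10].

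The exact solutions rest on unproved assumptions (those behind corner transfer matrices are discussed in [DAl26, Section 1.5]). We know of no proof of any of these exponents for the Baxter–Wu model. The closest rigorous results concern related models:

- For the four-state Potts model on $\mathbb Z^2$, the exponents were obtained in [CD+26] with an error $o(1)$. For instance, the critical two-point function is $|x|^{-1/4+o(1)}$. Such estimates do not detect logarithms.
- For the loop $O(2)$ model at $x=1/\sqrt2$, the box-crossing property was proved in [DGPS21]. The preprint [OAI26] gives convergence of the height function to the Gaussian free field. We do not use the latter.
- Baxter's formulas for the critical random-cluster model with $q>4$ were proved in [DAl26].

### 1.2 Main results for the Baxter–Wu model

We write $A\asymp B$ if $A/B$ is bounded above and below by positive constants.

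**Theorem 1.** *There exist $c,C>0$ such that, for all $K\in[K_c/2,K_c]$ and all $a,b$ in the same sublattice at distance $r>0$,*
$$c\,r^{-1/4}e^{-C(K_c-K)^{2/3}r}\le\langle\sigma_a\sigma_b\rangle_K\le C\,r^{-1/4}e^{-c(K_c-K)^{2/3}r}.$$

Spins in different sublattices are uncorrelated for $K\le K_c$, by Proposition 4 below. The next statement follows at once.

**Corollary 2.** *At $K_c$, the two-point function within a sublattice is $\asymp r^{-1/4}$. As $K\nearrow K_c$, the correlation length is $\asymp(K_c-K)^{-2/3}$ and the susceptibility is $\asymp(K_c-K)^{-7/6}$.*

The proof passes through the ordered phase. Let $\mathsf k(Q)$ be the elliptic modulus of nome $Q$. For $K>K_c$, define $t\in(0,1)$ by $\sinh^22K=1/\mathsf k(t^2)$.

**Theorem 3.** *For $K>K_c$,*
$$M(K)=\prod_{n\ge1}\frac{1-t^{6n-3}}{1+t^{6n-3}},\qquad f(K)=2K+\sum_{n\ge1}\frac{F(t^n)}n,$$
*where $F(T)=\dfrac{T^3(1-T)^3}{(1+T^2)(1+T^3)(1+T^4)}$. As $K\searrow K_c$, we have $M(K)\asymp(K-K_c)^{1/12}$ and*
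$$f(K)=f(K_c)+c_1(K-K_c)+(c_2+o(1))(K-K_c)^{4/3},\qquad c_2\ne0.$$

The formulas of Theorem 3 are those of the physics literature. We derive them by justifying Baxter's methods [Bax76, Bax82], through the eight-vertex description found by Baxter and Enting [BE76]. They involve no length scale, and so do not by themselves describe correlations at $K_c$. That step is carried out in Section 5.

### 1.3 The site representation

Call the vertices of the triangular lattice $\mathbb L:=\mathbb T_3$ *sites*. Each site is the centre of a hexagon with three vertices in $\mathbb T_1$ and three in $\mathbb T_2$. The vertices of $\mathbb T_1\cup\mathbb T_2$ correspond to the faces of $\mathbb L$. Set
$$v=4\sinh^22K,\qquad h=\log\sinh2K,\qquad z=e^{-2h}=4/v,$$
so that $K_c$ corresponds to $h=0$.

Given a finite set $D\subset\mathbb L$ of *closed* sites, call all other sites *open*. For each open site, join the three $\mathbb T_1$-vertices of its hexagon, and separately its three $\mathbb T_2$-vertices. Let $\kappa(D)$ be the number of finite components of the resulting graph on $\mathbb T_1\cup\mathbb T_2$. For finite $G\subset\mathbb L$, define
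$$\mu_{G,h}(D)=\frac{2^{\kappa(D)}v^{-|D|}}{Z_G}\qquad(D\subset G).$$

Call $G$ a *domain* if its complement is connected. The Baxter–Wu model in $G$ has free spins on $G$ and on the vertices all of whose hexagons are centred in $G$.

**Proposition 4.** *Let $G$ be a domain. The Baxter–Wu partition function in $G$ equals $(2v\cosh2K)^{|G|}Z_G$. The spins on $\mathbb T_1\cup\mathbb T_2$ are obtained by sampling $D$ from $\mu_{G,h}$, giving independent uniform signs to the finite components, and giving the sign $+$ to the infinite ones. Moreover, for every finite $D$,*
$$2^{\kappa(D)}v^{-|D|}=2^{\ell(D)}\,(1/\sqrt2)^{e(D)}\,e^{-2h|D|},\tag{1}$$
*where $e(D)$ is the number of edges of $\mathbb L$ between open and closed sites, and $\ell(D)$ is the number of loops separating them.*

*Proof.* The six products of consecutive spins around a hexagon multiply to $1$, so their sum is $\pm2$ or $\pm6$. It is $\pm6$ exactly when the hexagon is *frozen*, meaning that its spins are constant on each sublattice. Summing over the central spin therefore gives
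$$2\cosh2K\,(1+v\,\mathbf 1_{\rm frozen}).$$
Expand the product over hexagons, calling a site open when its second term is chosen. This gives the first two claims.

Let $E$ and $P$ count the edges and faces of $\mathbb L$ contained in $D$. Let $\kappa^+$ and $\kappa^-$ count the finite open and closed clusters. Then
$$\kappa=2\kappa^++P,\qquad \ell=\kappa^++\kappa^-,\qquad e=6|D|-2E,\qquad\kappa^--\kappa^+=|D|-E+P,$$
the last being Euler's formula. Hence $\kappa=\ell+2|D|-e/2$, which is (1). ∎

By (1), $\mu_{G,h}$ is the spin representation of [DGPS21] with $n=2$, $x=1/\sqrt2$, external field $h$ and plus boundary conditions. These values lie both on Nienhuis' critical line and in the range $nx^2\le1$ of positive association. A mapping from the critical Baxter–Wu model to the loop $O(2)$ model is known in physics [DG+10]; see also [HDJS13].

We record two results of [DGPS21]. Let $\Lambda_r$ be the ball of radius $r$ in $\mathbb L$. Write $\leftrightarrow$ for open connections and $\overset{*}{\leftrightarrow}$ for closed ones.

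- **Sharpness** (Theorem 7 there and its proof, based on [DRT19]). For $h>0$ there is $c>0$ such that the measure on $\Lambda_{2r}$ with closed boundary conditions satisfies
$$\mu^-_{\Lambda_{2r},h}\big[0\overset{*}{\leftrightarrow}\partial\Lambda_r\big]\le e^{-cr}.\tag{2}$$
- **Box crossing** (Theorems 1 and 5 there). At $h=0$, the annulus $\Lambda_{2r}\setminus\Lambda_r$ contains an open circuit around $\Lambda_r$ with probability at least $c$, whatever the configuration outside the annulus. The same holds for closed circuits, and for crossings of rectangles of fixed shape at macroscopic distance from the boundary.

In particular there is a unique infinite-volume measure $\mu_h$, and exchanging open and closed sites maps $\mu_h$ to $\mu_{-h}$. Put $\pi(r)=\mu_0[0\leftrightarrow\partial\Lambda_r]$. We shall deduce Theorem 1 together with the following statement about the loop $O(2)$ model.

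**Theorem 5.** *We have $\pi(r)\asymp r^{-1/8}$.*

**Organization.** Section 2 collects consequences of positive association, and Section 3 uses them to prove analyticity in the ordered phase. Section 4 proves Theorem 3. The last section proves Theorems 1 and 5.

## 2 Monotonicity and exponential decay

We also need the $j$-fold cover of $\mathbb T$ branched at a vertex $o\in\mathbb T_1\cup\mathbb T_2$. Two sites of a cover are adjacent if their hexagons share a vertex. The definitions above, and the first two claims of Proposition 4, apply without change. In Sections 2 and 3, we fix $j\ge1$ and $h>0$, and constants may depend on both.

The number of components of a graph is a supermodular function of its edge set. Thus the FKG lattice condition holds on covers, as it does in the plane [DGPS21, Proposition 8]. In particular, closed sites become more likely when $G$ grows, when $h$ decreases, or when other sites are conditioned to be closed.

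The boundary of a finite component counted by $\kappa(D)$ runs through the hexagons of a single closed cluster. By planarity, $\kappa$ is therefore additive over closed clusters, and
$$Z_G(z)=\sum_{\Gamma}w_z(\Gamma),\qquad w_z(\Gamma)=\prod_{\mathcal C\in\Gamma}2^{\kappa(\mathcal C)}(z/4)^{|\mathcal C|},\tag{3}$$
where $\Gamma$ ranges over families of disjoint, non-adjacent connected subsets of $G$. Write $|\Gamma|$ for the number of sites in $\Gamma$, and $\bar\Gamma$ for these sites together with their neighbours. Given that the members of $\Gamma$ are closed clusters, the rest of the configuration has law $\mu_{G\setminus\bar\Gamma,h}$.

Let $\mathcal C_i$ be the closed cluster of the site $i$, and set
$$p_G(i;z)=Z_{G\setminus\{i\}}(z)/Z_G(z).$$
For real $z$ this is the probability that $i$ is open. It is bounded below uniformly in $G$ and $i$.

**Lemma 6.** *For all finite $G$, all $i\in G$ and all $m,r\ge1$,*
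$$\mu_{G,h}[|\mathcal C_i|\ge m]\le Ce^{-cm},\qquad 0\le p_{G\cap\Lambda_r(i)}(i;z)-p_G(i;z)\le Ce^{-cr}.$$

*Proof.* Take a maximal $s$-separated set of sites. Call one of its points $a$ *bad* if a closed path starting in $\Lambda_s(a)$ travels distance $s$. Suppose $a$ is at distance more than $4s$ from $o$. By monotonicity and (2), it is bad with probability at most $Cs^2e^{-cs}$, conditionally on everything outside $\Lambda_{3s}(a)$. Only boundedly many points are closer to $o$. A large cluster of $m$ sites yields a set of at least $cm/s^2$ bad points, connected in a graph whose degree is bounded independently of $s$. Peierls' argument gives the first bound when $s$ is large.

For the second, reveal the closed clusters meeting $G\setminus\Lambda_r(i)$. They contain $i$ with probability at most $Ce^{-cr}$. Otherwise, the remaining configuration has law $\mu_{G',h}$ for some $G'\subset G\cap\Lambda_r(i)$, and monotonicity concludes. ∎

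Fix a total order on the sites of the plane, and lift it to the cover, breaking ties arbitrarily. With $G_i=\{i'\in G:i'\le i\}$, we have
$$\log Z_G=-\sum_{i\in G}\log p_{G_i}(i;z).\tag{4}$$
By Lemma 6, each term is determined by $G\cap\Lambda_r(i)$ up to an error $Ce^{-cr}$.

## 3 Analyticity in the ordered phase

The next lemma is proved by an induction in the style of Dobrushin and Shlosman [DS87]. We only ever pin sites to be open, so Lemma 6 is the only mixing estimate needed. For the Ising and random-cluster models, compare [Ott20, DG26].

**Lemma 7.** *Let $z_0\in(0,1)$ and $\varepsilon>0$. There is $\delta>0$ such that, for complex $z$ with $|z-z_0|<\delta$, all finite $G$ and all $i\in G$,*
$$Z_G(z)\neq0\qquad\text{and}\qquad|p_G(i;z)/p_G(i;z_0)-1|\le\varepsilon.$$

*Proof.* We may take $\varepsilon=r^{-2}$ with $r$ large. Up to isomorphism, there are finitely many pairs $(I,i)$ with $i\in I\subset\Lambda_r(i)$. Choose $\delta\le\varepsilon z_0$ so that the claim holds for these pairs with $e^{-r}$ in place of $\varepsilon$.

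We argue by induction on $|G|$. Let $B=\Lambda_{r+1}(i)\setminus\Lambda_r(i)$, and decompose (3) according to the family $\Gamma$ of clusters meeting $B$. The set $G\setminus(B\cup\bar\Gamma)$ splits into a part $I\subset\Lambda_r(i)$ and a part $O$ not adjacent to $I$. Define $q_\Gamma$ to be $p_I(i;z)$ if $i\in I$, to be $0$ if $i$ lies in a member of $\Gamma$, and to be $1$ otherwise. With $p_*=p_{G\cap\Lambda_r(i)}(i;z)$,
$$1-p_*\frac{Z_G}{Z_{G\setminus\{i\}}}=\sum_\Gamma T_\Gamma(z)\,(q_\Gamma-p_*),\qquad T_\Gamma(z)=\frac{w_z(\Gamma)Z_{I\cup O}}{Z_{G\setminus\{i\}}}.\tag{5}$$

If $i\in I$, write $Z_{I\cup O}=Z_{(I\cup O)\setminus\{i\}}/p_I(i;z)$. The set $(I\cup O)\setminus\{i\}$ is obtained from $G\setminus\{i\}$ by removing at most $C(r+|\Gamma|)$ sites. Applying the induction hypothesis to each removal gives
$$|T_\Gamma(z)|\le Ce^{C\varepsilon|\Gamma|}\,\mu[\Gamma],$$
where $\mu$ is the probability measure at $z_0$.

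We have $|\Gamma|\le\sum_{a\in B}|\mathcal C_a|$ and $\varepsilon|B|\le C/r$. Hölder's inequality and Lemma 6 thus show that $e^{C\varepsilon|\Gamma|}$ has a bounded second moment. Except with probability $Ce^{-cr}$, the set $\bar\Gamma$ avoids $\Lambda_{r/2}(i)$. In that case $|q_\Gamma-p_*|\le Ce^{-cr}$, by Lemma 6 and the choice of $\delta$.

By Cauchy–Schwarz, (5) is at most $Ce^{-cr}$ in modulus, with constants independent of $r$. Hence $Z_G(z)\ne0$ and $p_G(i;z)=p_*(1+O(e^{-cr}))$. The same holds at $z_0$, so the induction closes for large $r$. ∎

For a planar domain $G$, let $G^{(j)}$ be its preimage in the $j$-fold cover. Define
$$M_j=\lim_{G\nearrow\mathbb L}\langle\sigma_o\rangle_{G^{(j)}},\qquad R_j=\lim_{G\nearrow\mathbb L}\frac{Z_{G^{(j)}}}{Z_G^{\,j}}.$$
The first limit exists by monotonicity. The second exists by (4), because balls that stay away from $o$ lift isomorphically to the cover.

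**Proposition 8.** *The functions $f$, $M_j$ and $R_j$ are real-analytic on $(K_c,\infty)$.*

*Proof.* By Vitali's theorem, it suffices to bound the finite-volume approximations uniformly on a complex disc around each $z_0\in(0,1)$. For $f$, this follows from (4) and Lemma 7.

For $\log R_j$, group the terms of (4) according to their projection to the plane. The group at distance $d$ from $o$ is bounded on the disc, and is at most $Ce^{-cd}$ on its real diameter. By the two-constants theorem, it is at most $Ce^{-c'd}$ on a smaller disc. This bound is summable.

For $M_j$ we use inclusion–exclusion, as in [GP23]. The component of $o$ is finite if and only if some closed cluster, on its own, disconnects $o$ from infinity. Summing over families $\Gamma$ of such clusters,
$$\langle\sigma_o\rangle_G=\sum_\Gamma(-1)^{\#\Gamma}\,w_z(\Gamma)\frac{Z_{G\setminus\bar\Gamma}(z)}{Z_G(z)},$$
where $\#\Gamma$ is the number of clusters. By Lemma 7, each term is at most $e^{C\varepsilon|\Gamma|}$ times its modulus at $z_0$.

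A disconnecting cluster through $i$ has at least $c\,d(i,o)$ sites. Root each cluster at its first site, and sum over the clusters one at a time using the conditioning property stated after (3). The total is at most
$$\prod_i\Big(1+\sup_{G'}\mu_{G',h}\big[e^{C\varepsilon|\mathcal C_i|};\ |\mathcal C_i|\ge\max(1,c\,d(i,o))\big]\Big).$$
For small $\varepsilon$, this is finite by Lemma 6. ∎

## 4 Proof of Theorem 3

Let $\chi(w)=\prod_{n\ge1}(1+w^n)$. Along with the free energy, we prove the following statement, which is used again in Section 5.

**Proposition 9.** *For $K>K_c$ and $j$ a power of $2$,*
$$M_j=\frac{\chi(-t^{3j})}{\chi(t^{3j})},\qquad R_j=\frac{\chi(t^{3j})}{\chi(t^3)^j}.$$

The case $j=1$ is the formula for $M$. By Proposition 8, it suffices to prove these identities, and the formula for $f$, when $y:=\sqrt t$ is small. By symmetry we may take $o\in\mathbb T_1$.

### 4.1 Eight-vertex weights

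Set $\zeta^*=y^3/\zeta$ and
$$\vartheta(w)=\prod_{n\ge0}(1-y^{16n}w)(1-y^{16n+16}/w),\qquad S(\zeta)=\frac{y^2\,\vartheta(\zeta^2)}{\zeta\,\vartheta(y^8\zeta^2)},$$
$$\mathsf a(\zeta)=S(\zeta^*)/S(y^3),\qquad\mathsf d(\zeta)=S(\zeta)S(\zeta^*).$$

Consider a quadrangulation of a disc with spins on its vertices, equal to $+1$ on the boundary. The corners of each face carry parameters $\zeta,\zeta^*,\zeta,\zeta^*$ in cyclic order. A diagonal *disagrees* if the spins at its ends differ. The weight of the face is

- $1$ if neither diagonal disagrees;
- $\mathsf a(\zeta)$ if only the diagonal joining the $\zeta$-corners disagrees, and $\mathsf a(\zeta^*)$ if only the other one does;
- $\mathsf d(\zeta)$ if both disagree.

These are Baxter's eight-vertex weights with nome $y^8$, in which $S=\sqrt{\mathsf k}\operatorname{snh}$. They satisfy two algebraic identities, both consequences of the addition formula for $\operatorname{sn}$ [Bax82, Chapters 10 and 13].

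**Star–triangle relation.** Suppose an interior vertex has degree three, and its corner parameters multiply to $y^6$. Replace its three faces by the other tiling of their union, each face keeping its parameters under translation. This *flip* does not change the weight summed over the central spin.

**Inversion relation.** Suppose an interior vertex has degree two, with corner parameters $\zeta^*$ and $y^3\zeta$. Then the sum over its spin is $I(\zeta):=1-S(\zeta)^2/S(y^3)^2$ times the indicator that the two vertices opposite to it carry the same spin.

For $y\le1/2$ and $y^3\le|\zeta|\le1$, the product formula gives
$$|\mathsf a(\zeta)|\le C|\zeta|,\qquad|\mathsf d(\zeta)|\le Cy.\tag{6}$$
As $y\to0$ with $\zeta$ fixed, $\mathsf a(\zeta)\to\zeta$, while $\mathsf a(\zeta^*)$ and $\mathsf d(\zeta)$ tend to $0$.

We now recall the link with the Baxter–Wu model [BE76]. Ramanujan's identity for the Göllnitz–Gordon continued fraction [CH97] reads $S(y)^{-1}-S(y)=2\,\mathsf k(t^2)^{-1/2}$. Hence $S(y)=e^{-2K}$. Also, $S(y^2)=1$ and $S(y^3)=1/S(y)$. With $u=e^{-4K}$, it follows that
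$$\mathsf a(y^2)=u,\qquad\mathsf a(y)=\mathsf d(y)=\sqrt u.$$

Delete from $\mathbb T$ the edges between $\mathbb T_2$ and $\mathbb T_3$. This gives the *rhombille tiling*, with three lozenges per hexagon. Put $y$ on acute corners and $y^2$ on obtuse ones. Summing over the centre of a hexagon gives $1+u^3$ if the hexagon is frozen, and $u+u^2$ otherwise. This equals $u(1+u)(1+v\mathbf 1_{\rm frozen})$. The two models therefore have the same law on $\mathbb T_1\cup\mathbb T_2$, and their partition functions differ by the factor $e^{6K|G|}$.

### 4.2 The cluster expansion

Assume that every vertex, except possibly a marked one $o$, lies in at most eight faces. Call a diagonal a *wall* if the other diagonal of its face disagrees. Spin configurations correspond bijectively to sets of walls with even degree at every vertex.

Group the faces carrying walls into *polymers*, two faces being linked if they share a vertex other than $o$. Each polymer has even degrees away from $o$, hence also at $o$. Thus $Z$ is a polymer partition function, and $\sigma_o$ is a product of signs, one for each polymer.

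By [KP86], there is an absolute constant $\lambda_0$ with the following property. If every polymer with $m$ faces has weight at most $\lambda_0^m$ in modulus, then $Z\ne0$ and
$$\log Z=\sum_X\Phi(X),\qquad\sum_{X\ni\mathsf f}|\Phi(X)|e^{|X|}\le1\quad\text{for each face }\mathsf f.\tag{7}$$
Here $X$ ranges over clusters of polymers, and $|X|$ is the number of faces they cover. The same holds with the signs of $\sigma_o$ included.

By (6), we may fix a small $\eta>0$ such that (7) applies whenever $y\le\eta^2$ and all parameters lie in
$$\mathcal A=\{\zeta: y^3/\eta\le|\zeta|\le\eta\}.$$

For a quadrangulation $\mathcal T$, with double cover $\mathcal T'$ branched at $o$, set
$$M(\mathcal T)=\langle\sigma_o\rangle_{\mathcal T},\qquad R(\mathcal T)=Z(\mathcal T')/Z(\mathcal T)^2.$$
Both quantities are invariant under flips at vertices other than $o$, since these lift to $\mathcal T'$.

A cluster that does not wind around $o$ has no effect on $\sigma_o$, and it has exactly two lifts to $\mathcal T'$. So $\log M$ and $\log R$ are sums over clusters whose projection to $\mathcal T$ winds around $o$. In a tiling by unit rhombi, such a cluster stays within distance $2|X|$ of $o$. By (7), we obtain **locality**: for tilings by finitely many shapes of rhombi, and for their covers, $\log M$ and $\log R$ are determined by the ball of radius $N$ around $o$, up to an error tending to $0$ with $N$ uniformly in the parameters.

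### 4.3 Cones

For $k\ge3$, glue $k$ quadrants of $N\times N$ faces cyclically around $o$. In the $i$-th quadrant, each face has parameter $\zeta_i\in\mathcal A$ at its corner nearest to $o$. By locality, $M$ and $R$ converge as $N\to\infty$ to holomorphic functions of $\zeta_1,\dots,\zeta_k$.

A cluster contributing to $\log M$ or $\log R$ meets at least $k$ quadrants. In particular, it crosses one of them from side to side. If that crossing starts from the $n$-th face along a side, the cluster covers at least $\max(n,k)$ faces. So (7) gives, uniformly in $N$,
$$|\log M|+|\log R|\le Ck^2e^{-k}.\tag{8}$$

**Lemma 10.** *For $k\ge4$, the limits of $M$ and $R$ equal $\chi(-w)/\chi(w)$ and $\chi(w^2)/\chi(w)^2$ respectively, where $w=\zeta_1\cdots\zeta_k$.*

*Proof. Step 1: the limits depend only on $w$.* Take adjacent quadrants with parameters $\zeta,\zeta'$ such that $\zeta\zeta'\in\mathcal A$. Complete their union to a hexagon by attaching a third $N\times N$ rhombus, with parameter $\zeta\zeta'$ at the corner where the three meet. By locality, this does not change the limits. A sequence of $N^3$ flips then brings the new rhombus to $o$. By locality again, the pair $(\zeta,\zeta')$ may be merged into $\zeta\zeta'$. Conversely, a parameter may be split.

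Split off factors $\eta$ until every parameter has modulus in $(\eta^2,\eta]$. Then go through the sequence, merging consecutive parameters and splitting off factors $\eta$ again. This is allowed since $y^3\le\eta^5$. We reach $(\eta,\dots,\eta,\zeta)$ with $\eta^2<|\zeta|\le\eta$, and this sequence is determined by $w$.

The limits are thus functions $\mathcal M(w)$ and $\mathcal R(w)$, holomorphic for $0<|w|<\eta^4$. By (8), they extend holomorphically to $w=0$.

*Step 2: their Taylor coefficients are integers.* Take all $\zeta_i$ equal to $\eta$. The partition function of one quadrant, as a function of the spins on its two sides, is a real symmetric matrix commuting with $\sigma_o$. Let $1=\lambda_1\ge\lambda_2\ge\dots\ge0$ be the normalized eigenvalues of its square, and let $s_i$ be the corresponding values of $\sigma_o$. For $k=2l$,
$$M=\frac{\sum_is_i\lambda_i^l}{\sum_i\lambda_i^l},\qquad R=\frac{\sum_i\lambda_i^{2l}}{(\sum_i\lambda_i^l)^2}\le\frac1{\sum_i\lambda_i^l}.$$
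By (8), there is $l_0$ such that $\sum_i\lambda_i^{l_0}\le3/2$ for all $N$. Along a subsequence, every $\lambda_i$ and $s_i$ converges, and the two formulas pass to the limit for $l>l_0$.

Expanding the denominators, we find that $\mathcal M(\eta^{2l})$ and $\mathcal R(\eta^{2l})$ are absolutely convergent sums $\sum_\lambda n_\lambda\lambda^l$. The coefficients $n_\lambda$ are integers, and the numbers $\lambda$ accumulate only at $0$. Such an expansion is unique, as one sees by letting $l\to\infty$. Comparison with the Taylor series proves the claim.

*Step 3: evaluation.* The Taylor coefficients are Cauchy integrals over the cones $(\eta,\eta,\eta,\zeta)$ with $|\zeta|=\eta^2$. They are therefore continuous in $y\in[0,\eta^2]$. Being integers, they equal their values at $y=0$.

At $y=0$, all vertices at graph distance $n$ from $o$ must carry the same spin $\tau_n$. The event $\tau_{n-1}\ne\tau_{n+1}$ costs a factor $w^n$. Hence $Z=\prod_{n\le N}(1+w^n)$, and $\sigma_o=\prod_{n\text{ odd}}\tau_{n-1}\tau_{n+1}$. The formulas follow. ∎

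*Proof of Proposition 9.* Let $e_1,e_2,e_3$ be unit vectors of $\mathbb T$ at mutual angles $2\pi/3$. Lozenge tilings correspond to *height functions* $H:\mathbb T\to\mathbb Z$, which satisfy $H(a+e_i)-H(a)\in\{1,-2\}$ and $H(o)\in3\mathbb Z$. Maxima and minima of height functions are height functions. Two height functions that differ on a finite set are connected by flips at vertices of that set [Thu90].

The rhombille tiling has a height function $H_0$ with values in $\{-1,0,1\}$. A tiling by translates of a single lozenge has an affine height function $H_1$ with $H_1(o)=0$. Let $d(a,b)$ be the least number of steps $e_i$ leading from $a$ to $b$, and set
$$H^+=\max\{H_0,\ 3N-d(\cdot,o)\},\qquad H^-=\min\{H_0,\ d(o,\cdot)-3N\}.$$
Then $\max\{H^-,\min\{H^+,H_1\}\}$ equals $H_0$ outside a finite set, and equals $H_1$ within distance $cN$ of $o$. In particular, the flips leading to it from $H_0$ avoid $o$.

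By flip invariance and locality, the $j$-fold cover of the rhombille tiling has the same limits as the cone with $4j$ parameters alternately equal to $y^2$ and $y$. Their product is $t^{3j}$. Lemma 10 gives $M_j$ and $R_{2j}/R_j^2$. Since $R_1=1$, the result follows. ∎

### 4.4 The free energy

Consider a rectangular grid in which a row has *parameter* $\zeta$ if all its south-west corners do. Start from $2N$ rows of length $N$ with parameter $y^{3/2}$. Insert rows with parameters $\zeta_1,\dots,\zeta_n$ in the middle, and let $e(\zeta_1,\dots,\zeta_n)$ be the limit of $N^{-1}$ times the resulting change in $\log|Z|$. We allow at most two *special* rows, with arbitrary parameters in $y^3\le|\zeta|\le1$. All other inserted rows have parameter $y$ or $y^{3/2}$.

The expansion (7) still applies when $y$ is small. Indeed, by (6), all wall weights are $O(y)$, except for single walls along one diagonal direction in each special row, whose weights are $O(1)$. These cheap diagonals form paths of length at most two. By parity, every cheap wall is within bounded distance of an expensive face of its polymer. So a polymer with $m$ faces has weight at most $(Cy^c)^m$.

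It follows that the limit exists. Moreover, $e(\zeta)$ is harmonic in the annulus $y^3<|\zeta|<1$ and continuous on its closure. Reflection and complex conjugation give
$$e(\zeta)=e(\zeta^*)=e(\bar\zeta).$$

Next, $e$ is additive. To exchange a row of parameter $\zeta$ with an adjacent row of parameter $y^{3/2}$, attach one face at their right end, chosen so that a flip is possible. Push it to the left end by $N$ flips. At either end, three corners of this face lie on the boundary. Its only non-trivial weight is then $\pm S(\zeta y^{-3/2})/S(y^3)=O(y^{3/2})$, so it changes $\log|Z|$ by $O(1)$. Repeating this exchange, we can separate the inserted rows as far as we like. By (7),
$$e(\zeta_1,\dots,\zeta_n)=\sum_i e(\zeta_i).$$

Now let $|\zeta|=1$, and insert a row of parameter $\zeta$ directly below a row of parameter $y^3\zeta$. At their left end, identify the top and bottom vertices. The middle vertex becomes an interior vertex of degree two, and $\log|Z|$ changes by $O(1)$. Applying the inversion relation $N$ times removes both rows and gives a factor $I(\zeta)^N$. Since $e(y^3\zeta)=e(1/\zeta)=e(\zeta)$, we get $2e(\zeta)=\log I(\zeta)$ on the unit circle.

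Comparing zeros and poles shows that $I(\zeta)$ is proportional to $\vartheta(y^6\zeta^2)\vartheta(y^6\zeta^{-2})/\vartheta(y^8\zeta^2)^2$. Using $I(1)=1$,
$$\log I(\zeta)=\sum_{n\ge1}r_n(2-\zeta^{2n}-\zeta^{-2n}),\qquad r_n=\frac{t^{3n}(1-t^n)^2}{n(1-t^{8n})}.$$
The harmonic function with these boundary values and the symmetry $\zeta\mapsto\zeta^*$ is
$$e(\zeta)=\operatorname{Re}\sum_{n\ge1}r_n\Big(1-\frac{\zeta^{2n}+t^{3n}\zeta^{-2n}}{1+t^{3n}}\Big).$$
In particular, $e(y)=\sum_nF(t^n)/n$. By additivity, $e(y)$ is the free energy per face of the grid in which all rows have parameter $y$.

Finally, the height function $H^+$ replaces a triangular region of the rhombille tiling by three pieces of that grid, and it does not change $Z$. Comparing the terms of order $N^2$ in (7), the two tilings have the same free energy per face. There is one face per vertex of $\mathbb T$, so $f=2K+e(y)$.

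### 4.5 Asymptotics

Write $t=e^{-s}$ and $\epsilon=e^{-\pi^2/(2s)}$. The modular transformation of the complementary modulus $\mathsf k'$ gives
$$1-e^{-4h}=\mathsf k'(t^2)^2=16\epsilon+O(\epsilon^2),\qquad M=\mathsf k'(t^3)^{1/4}\sim\sqrt2\,\epsilon^{1/12}.\tag{9}$$
In particular, $h=4\epsilon+O(\epsilon^2)$.

Since $F(1/T)=-F(T)$, the function $g(a)=F(e^{-a})/a$ is even, and $g(0)=0$. By Poisson summation,
$$\sum_{n\ge1}\frac{F(t^n)}n=\frac12\sum_{k\in\mathbb Z}\int_{\mathbb R}g(a)e^{2\pi ika/s}\,da.$$
The only poles of $g$ with $0\le\operatorname{Im}a\le3\pi/8$ are simple poles at $i\pi/4$ and $i\pi/3$. Shifting the contour, the sum equals
$$b_0+b_1\epsilon+b_2\epsilon^{4/3}+O(\epsilon^{3/2}),\qquad b_2\ne0.$$
This completes the proof of Theorem 3. ∎

## 5 Proofs of Theorems 1 and 5

The aim is to show that $h^{-2/3}$ is the scale at which $\mu_h$ departs from $\mu_0$. The spectrum of the corner transfer matrix shows that $\mu_h$ is supercritical above this scale. The free energy, together with the FKG inequality, shows that $\mu_h$ is comparable to $\mu_0$ below it. This avoids the theory of pivotal points used for the random-cluster model in [DM22].

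### 5.1 The input from the corner transfer matrix

Fix $h\in(0,1]$. Let $o_0\in\mathbb T_1$, $o_1\in\mathbb T_2$, $o_2,\dots$ be consecutive vertices along a ray of $\mathbb T$. Let $o_m'$ be the image of $o_m$ under the rotation by $2\pi/3$ about $o_0$. We say that two vertices of $\mathbb T_1$ are connected by a closed path if such a path joins the corresponding faces of $\mathbb L$.

**Proposition 11.** *There is an absolute constant $c>0$ such that, for every multiple $m$ of $3$,*
$$\mu_h\big[o_m\overset{*}{\leftrightarrow}o_m'\big]\le\exp(-c\,h^{2/3}m).$$

*Proof. Step 1: density matrices.* Let $G$ be the set of sites within graph distance $N$ of $o_0$ in $\mathbb T$. Let $A$ be the Baxter–Wu partition function of the wedge between the two rays, viewed as a matrix indexed by the free spins on them. It commutes with $\sigma_{o_0}$. It is positive semidefinite, because the bisector of the wedge is a lattice line and an axis of symmetry. Put $\rho=A^3/\operatorname{tr}A^3$. As $N\to\infty$,
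$$\operatorname{tr}\rho^j\to R_j,\qquad\operatorname{tr}(\sigma_{o_0}\rho^j)\to R_jM_j.$$

By Proposition 9 and the uniqueness used in Lemma 10, the eigenvalues of $\rho$ converge to the numbers $t^{3n}/\chi(t^3)$, $n\ge0$. The multiplicity of the $n$-th number is the coefficient of $w^n$ in $\chi$, and
$$\sigma_{o_0}=(-1)^n\quad\text{on the corresponding eigenvectors.}\tag{10}$$
The limiting eigenvalues sum to $1$, so the total mass of the small eigenvalues is small, uniformly in $N$.

Define $\rho'$ in the same way, with centre $o_1$ and the domain $G'$ of radius $N-1$. It has the same limiting spectrum, and (10) holds for $\sigma_{o_1}$. Let $\tilde\rho$ be obtained from $\rho$ by tracing out $\sigma_{o_0}$ and keeping only the part that commutes with $\sigma_{o_1}$.

The numbers $\operatorname{tr}\tilde\rho^2$, $\operatorname{tr}\tilde\rho\rho'$ and $\operatorname{tr}\rho'^2$ are normalized partition functions on the double cover branched at $o_1$. The two sheets are $(G,G)$, $(G,G')$ and $(G',G')$ respectively, glued along the ray. The domains $G$ and $G'$ coincide within distance $cN$ of the ray. By (4) and Lemma 6, the second number is asymptotic to the geometric mean of the other two, and these both tend to $R_2$. Therefore
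$$\operatorname{tr}(\tilde\rho-\rho')^2\to0.\tag{11}$$

*Step 2: disorder correlations.* Let $X$ be the permutation matrix that flips those spins among $o_0,\dots,o_m$ which are not in the sublattice of $o_m$. Let $X'$ be its restriction to $o_1,o_2,\dots$. The number
$$\operatorname{tr}(\rho^{1/3}X\rho^{2/3}X)=\operatorname{tr}(AXA^2X)/\operatorname{tr}A^3$$
is the ratio by which the partition function changes when $K$ is replaced by $-K$ on a fixed finite set of faces. It is the expectation of a local function, so it has a limit $g_m$, with $g_0=1$. By translation invariance of $\langle\cdot\rangle_K$, the same expression for $(\rho',X')$ tends to $g_{m-1}$.

A direct count shows that $o_m$ and $o_m'$ are the only vertices lying in an odd number of the reversed faces. Suppose $3$ divides $m$, so that both belong to $\mathbb T_1$. Repeat the proof of Proposition 4. Each open hexagon now imposes signed constraints on its spins. Given $D$, there are either $2^{\kappa(D)}$ solutions or none. There are none only if a cycle of constraints on $\mathbb T_2$, possibly through the boundary, separates $o_m$ from $o_m'$. A closed path between them excludes this. Hence
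$$\mu_h\big[o_m\overset{*}{\leftrightarrow}o_m'\big]\le g_m.\tag{12}$$

*Step 3: data processing.* For density matrices $\rho,\tau$ with eigenpairs $(p_i,u_i)$ and $(q_k,v_k)$, define
$$Q_\varphi(\rho,\tau)=\sum_{i,k}\varphi(p_i,q_k)\,|\langle u_i,v_k\rangle|^2.$$
These are Petz's quasi-entropies [Pet86], and we recall the proof of their monotonicity. For $b>0$ and $\varphi_b(p,q)=pq/(q+bp)$, minimizing entry by entry gives
$$Q_{\varphi_b}(\rho,\tau)=\min_Y\ \Big\{\operatorname{tr}\big[\rho(1-Y)(1-Y)^*\big]+b^{-1}\operatorname{tr}\big[\tau Y^*Y\big]\Big\}.$$
Restrict $Y$ to matrices acting on $o_1,o_2,\dots$ and commuting with $\sigma_{o_1}$. This yields
$$Q_\varphi(\rho,X\rho X)\le Q_\varphi(\tilde\rho,X'\tilde\rho X')\tag{13}$$
for $\varphi=\varphi_b$, and hence for every positive mixture of the $\varphi_b$.

For $0<\operatorname{Re}\xi<1$,
$$\int_0^\infty\varphi_b(p,q)\,b^{\xi-1}db=\frac{\pi}{\sin\pi\xi}\,p^{1-\xi}q^{\xi}.$$
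Use this with $\xi=2/3$ and $\xi=2/3+i\omega$. Since $|\sin\pi(2/3+i\omega)|\le e^{\pi\omega}$, the function
$$\varphi(p,q)=p^{1/3}q^{2/3}\big(1+\varepsilon\cos(\omega\log(q/p))\big)$$
is a positive mixture of the $\varphi_b$ whenever $0\le\varepsilon\le\frac12e^{-\pi\omega}$. We choose $\omega=\pi/(3s)$, where $t=e^{-s}$. On the $n$-th and $n'$-th limiting eigenvalues, the cosine then equals $(-1)^{n-n'}$.

*Step 4: the limit $N\to\infty$.* By Hölder's inequality, the terms of $Q_\varphi$ with $p_i<\delta$ contribute at most $2(\sum_{p_i<\delta}p_i)^{1/3}$, and similarly for $q_k$. These bounds are uniformly small for $\rho$ and $\rho'$. They are also small for $\tilde\rho$, which has trace one and, by (11), the same limiting eigenvalues. Away from $0$, we may approximate $\varphi$ by $pq$ times a polynomial. By (11), we may thus replace $\tilde\rho$ by $\rho'$ in the limit of (13).

Taking $\varepsilon=0$ gives $g_m\le g_{m-1}$ for every $m\ge1$. Now let $3$ divide $m$. Then $X$ preserves $\sigma_{o_0}$, while $X'$ reverses $\sigma_{o_1}$. By (10), only even $n-n'$ contribute to the left side of (13), and only odd $n-n'$ contribute to the right side. Hence
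$$(1+\varepsilon)g_m\le(1-\varepsilon)g_{m-1},\qquad\varepsilon=\tfrac12e^{-\pi^2/(3s)}.$$
By (9), $\varepsilon\asymp h^{2/3}$. Together with (12), this proves the proposition. ∎

### 5.2 Probabilistic estimates below the correlation length

From now on, constants are absolute. We use two standard consequences of box crossing and the FKG inequality.

- Gluing paths with circuits gives $\pi(2r)\asymp\pi(r)$ and $\pi(r)\,\mu_0[\Lambda_{r}\leftrightarrow\partial\Lambda_R]\asymp\pi(R)$ for $r\le R$.
- Conditioning on the configuration outside $\Lambda_{2r}$ multiplies the $\mu_0$-probability of a monotone event in $\Lambda_r$ by at most $C$. The same holds with inside and outside exchanged. To see this, condition on an extremal circuit in the annulus.

For $U\subset\mathbb L$, let $W_U$ be the number of open sites of $U$ minus the number of closed ones.

**Lemma 12.** *For all $\lambda\in\mathbb R$ and $U\subset\Lambda_r$,*
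$$\mu_0[e^{\lambda W_U}]\le\exp(Cr^2|\lambda|^{4/3}).$$

*Proof.* Let $p(\lambda)=\lim|B|^{-1}\log\mu_0[e^{\lambda W_B}]$, the limit being along rhombi $B$. Boundary conditions change the weights by at most $e^{C|\partial B|}$. By Proposition 4, $p(h)$ therefore differs from $3f(K)$ by a function analytic at $h=0$. Theorem 3 gives $p(\lambda)=b\lambda+O(\lambda^{4/3})$ as $\lambda\searrow0$. The right derivative $b$ is the mean spin under the limit of $\mu_{G,0}$. This limit is $\mu_0$, so $b=0$. As $p$ is even and $p(\lambda)\le|\lambda|$, we get $p(\lambda)\le C|\lambda|^{4/3}$ for all $\lambda$.

Tile the plane by translates of a rhombus $B\supset\Lambda_r$ of side $O(r)$. The FKG inequality gives $\mu_0[e^{\lambda W_B}]\le e^{|B|p(\lambda)}$. It also gives $\mu_0[e^{\lambda W_U}]\le\mu_0[e^{\lambda W_B}]$, since $\mu_0[e^{\lambda W_{B\setminus U}}]\ge1$ by Jensen's inequality. ∎

For $h\in(0,1]$, set $L=\lceil h^{-2/3}\rceil$.

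**Lemma 13.** *For $r\le L$,*
$$\mu_h[0\leftrightarrow\partial\Lambda_r]\le C\pi(r),\qquad\mu_h\big[0\overset{*}{\leftrightarrow}\partial\Lambda_r\big]\ge c\,\pi(r).$$
*Moreover, $\mu_h[E]\ge c\,\mu_0[E]^2$ for every decreasing event $E$ determined by $\Lambda_{2r}$.*

*Proof.* Write $W=W_{\Lambda_{4r}}$ and $\mathcal E=\{0\leftrightarrow\partial\Lambda_r\}$. We first show that
$$\mu_0[e^{hW}\mid\mathcal E]\le C.\tag{14}$$
Partition $\Lambda_{4r}$ into dyadic annuli $U_0,\dots,U_n$, with $U_i\subset\Lambda_{2^i}$ and $2^n\asymp r$. The event $\mathcal E$ implies one open arm inside $U_i$ and one outside it, both at distance of order $2^i$ from $U_i$. By the two facts above, the law of the configuration in $U_i$ given $\mathcal E$ has bounded density with respect to $\mu_0$.

Apply Hölder's inequality with exponents $p_i=2^{n-i+1}$, and then Lemma 12:
$$\mu_0[e^{hW}\mid\mathcal E]\le\prod_{i=0}^n\Big(C\exp\big(C4^i(hp_i)^{4/3}\big)\Big)^{1/p_i}.$$
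Since $4^i(hp_i)^{4/3}\le Cr^2h^{4/3}\le C$, this proves (14).

Let $\nu$ be $\mu_0$ tilted by $e^{hW}$. Its normalizing constant lies in $[1,C]$. Let $\mathcal O$ be the event that $\Lambda_{4r}\setminus\Lambda_{2r}$ contains an open circuit around $\Lambda_{2r}$. By the FKG inequality, $\nu[\mathcal O]\ge c$. Inside the outermost such circuit, $\nu$ is a measure $\mu_{G,h}$, which dominates $\mu_h$. So $\nu[\,\cdot\mid\mathcal O]$ dominates $\mu_h$ on $\Lambda_{2r}$.

For the increasing event $\mathcal E$, this and (14) give $\mu_h[\mathcal E]\le C\nu[\mathcal E]\le C\pi(r)$.

For decreasing $E$, box crossing gives $\mu_0[E\cap\mathcal O]\ge c\,\mu_0[E]$. By Cauchy–Schwarz,
$$\mu_h[E]\ge\nu[E\cap\mathcal O]\ge c\,\frac{\mu_0[E]^2}{\mu_0[e^{-hW};E]}.$$
The denominator is at most $C$, by Lemma 12. When $E=\{0\overset{*}{\leftrightarrow}\partial\Lambda_r\}$, it is at most $C\pi(r)$, by (14) with open and closed exchanged. ∎

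In particular, under $\mu_h$, closed circuits and crossings at scales up to $L$ have probability bounded below.

### 5.3 Wrapping up the proof

For $x\in\mathbb L$, let $\phi(x)=\mu_h[\Lambda_L\overset{*}{\leftrightarrow}x+\Lambda_L]$. We claim that
$$\phi(x)\le Ce^{-c|x|/L}.\tag{15}$$
We may assume that $|x|\ge10L$. Let $\bar x$ be the mirror image of $x$ in the nearest axis of $\mathbb L$. Then $x+\bar x$ lies on that axis and $|x+\bar x|\ge|x|$. Glue paths using closed circuits at scale $L$. The FKG inequality and Lemma 13 give
$$\phi(n(x+\bar x))\ge(c\,\phi(x))^{2n}.$$
Closing all sites of the two end boxes costs a factor independent of $n$. The vector $o_m-o_m'$ consists of $m$ steps along an axis of $\mathbb L$. Comparing with Proposition 11 and letting $n\to\infty$ along multiples of $3$ proves (15).

*Proof of Theorem 5.* Let $R=C_0L$. A closed circuit surrounding $\Lambda_R$ has, for some $k\ge0$, two sites in $\Lambda_{2^{k+1}R}$ at distance at least $2^kR$ from each other. By (15) and a union bound over boxes of size $L$, such a circuit exists with probability at most
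$$\sum_{k\ge0}C(2^kC_0)^4e^{-c2^kC_0}.$$
Fix $C_0$ so that this sum is at most $1/2$. Then $\mu_h[\Lambda_R\leftrightarrow\infty]\ge1/2$.

Combine this event with an open arm to $\partial\Lambda_{2R}$ and an open circuit in $\Lambda_{2R}\setminus\Lambda_R$. Since $\mu_h$ dominates $\mu_0$, the FKG inequality and Lemma 13 give
$$c\,\pi(L)\le\mu_h[0\leftrightarrow\infty]\le C\pi(L).$$
By Proposition 4, $M(K)$ is between $\mu_h[0\leftrightarrow\infty]$ and three times that number. Theorem 3 now gives $\pi(L)\asymp h^{1/12}\asymp L^{-1/8}$. Every positive integer is such an $L$. ∎

*Proof of Theorem 1.* Let $K\in[K_c/2,K_c]$, and now put $h=-\log\sinh2K$. Then $h\in[0,1]$ and $h\asymp K_c-K$. Set $L=\infty$ if $h=0$. By translation invariance, we may take $a,b\in\mathbb T_1$. There is no infinite open cluster under $\mu_{-h}$, so Proposition 4 gives
$$\langle\sigma_a\sigma_b\rangle_K=\mu_{-h}[a\leftrightarrow b]=\mu_h\big[a\overset{*}{\leftrightarrow}b\big].$$
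Let $r'$ be a small constant multiple of $\min(r,L)$.

For the upper bound, the event requires closed arms of length $r'$ from $a$ and from $b$. It also requires a closed connection between the balls of radius $2r'$ around them, running outside these balls. Given the configuration outside its ball, each arm has probability at most $C\pi(r')$, because $h\ge0$. By (15), the connection has probability at most $Ce^{-cr/L}$.

For the lower bound, join two such arms by a chain of $O(1+r/L)$ closed circuits and crossings at scale $r'$. By Lemma 13 and the FKG inequality, this has probability at least $c\,\pi(r')^2e^{-Cr/L}$.

By Theorem 5, $\pi(r')^2\asymp\min(r,L)^{-1/4}$. When $r>L$, the factor $(r/L)^{1/4}$ is absorbed by changing the constant in the exponential. ∎
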